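\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\IMM}{\mathsf{IMM}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vm}{\mathbf{m}}
\DeclareMathOperator{\ml}{ml}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lev}{lev}

\title{Exponential functional lower bounds for\\ constant-depth arithmetic circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

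\begin{document}
\maketitle

\begin{abstract}
A circuit \emph{functionally} computes a polynomial if the two agree on all Boolean inputs. Forbes, Kumar and Saptharishi proved an exponential functional lower bound, for a degree-$d$ polynomial in $\mathsf{VNP}$, against depth-$4$ circuits of formal degree $d$ and constant individual degree. We remove the condition on individual degree and extend the result to every constant depth. Over any field, and for $d\le n^{1/25}$, we prove the following functional lower bounds for the iterated matrix multiplication polynomial $\IMM_{n,d}$.
\begin{itemize}
\item Depth-$5$ circuits of formal degree $d+\delta$ need size $n^{\Omega(\min\{\sqrt d,\,d/(\delta+1)\})}$. This is tight for $\delta=O(\sqrt d)$.
\item Circuits of product-depth $\Delta$ and arbitrary formal degree, whose output has degree at most $d+\delta$, need size $n^{\Omega((d/(\delta+1))^{1/5^{\Delta}})}$.
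\end{itemize}
The case $\delta=0$ of the second result gives exponential lower bounds for general constant-depth circuits in the usual syntactic sense. The main tool is a structure theorem: modulo an ideal with few generators, each of \emph{unbalanced bidegree}, the output of a constant-depth circuit and its low-order derivatives have small degree.
\end{abstract}

\section{Introduction}

Most lower bounds for arithmetic circuits show that no small circuit outputs one particular formal polynomial. Boolean applications require more, since they must exclude every polynomial that takes the right values on Boolean inputs. Forbes, Kumar and Saptharishi~\cite{FKS16} studied this stronger kind of lower bound for circuits of small depth.

\begin{definition}[Functional computation]
A circuit $C$ \emph{functionally computes} a polynomial $P$ if $C$ and $P$ agree at every $0/1$ point. It functionally computes $P$ \emph{up to weight $d$} if they agree at every $0/1$ point with at most $d$ ones.
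\end{definition}

Our lower bounds assume only the second, weaker, kind of agreement. The hard polynomial is
\[
\IMM_{n,d}=\sum_{\substack{p_1,\dots,p_{d-1}\in[n]\\ p_0=p_d=1}}x^{(1)}_{p_0,p_1}x^{(2)}_{p_1,p_2}\cdots x^{(d)}_{p_{d-1},p_d},
\]
the $(1,1)$ entry of a product of $d$ generic $n\times n$ matrices. It lies in $\mathsf{VP}$.

\subsection{Motivation}

\paragraph{The restriction on individual degree:}
The main theorem of~\cite{FKS16} is a functional lower bound of $\exp(\Omega(\sqrt d\log d))$ for a degree-$d$ polynomial in $\mathsf{VNP}$ with $\mathrm{poly}(d)$ variables. It applies to $\Sigma\Pi\Sigma\Pi$ circuits of formal degree $d$ and individual degree $O(1)$. That paper also shows that strong functional bounds for depth four, with no degree restrictions at all, would give new lower bounds against $\mathsf{ACC}^0$. This makes it important to know how far the restrictions can be relaxed. The later depth-$4$ and constant-depth bounds of~\cite{Chi21,GHT22,HLT24} all retain a bound on the individual degree.

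\paragraph{Exponential lower bounds at constant depth:}
A functional lower bound implies a syntactic one, so an exponential functional bound at every constant depth must first overcome a syntactic obstacle. Limaye, Srinivasan and Tavenas~\cite{LST21} proved superpolynomial bounds at every constant depth. Their exponent was improved in~\cite{BDS22}, and Forbes~\cite{For24} extended the bounds to all fields. These proofs work with degree $d=O(\log n)$, so the bounds are only quasipolynomial. Proving exponential bounds is Open Problem~1.2 of~\cite{AGKST22}. It was recently solved for homogeneous depth-$5$ circuits in characteristic zero~\cite{Ope26}. (Over a fixed finite field, exponential bounds for suitable polynomials follow from~\cite{Raz87,Smo87}. That method does not apply to infinite fields.)

\subsection{Functional vs syntactic computation}

Suppose that $f$ has degree $d+\delta$ and agrees on the cube with a multilinear form $P$ of degree $d$. If $\delta=0$, it is easy to see that $f$ and $P$ have the same coefficient on each multilinear monomial of degree $d$. Even then $f$ can have many other monomials. The usual way to discard them, set-multilinearization, costs a factor of $d^{O(d)}$, which is too much for an exponential bound.

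If $\delta>0$, the coefficients of $P$ need not appear in $f$ at all, because a monomial such as $x_1^3x_2$ contributes to the coefficient of $x_1x_2$. However, a monomial of $f$ with exactly $d$ distinct variables repeats at most $\delta$ of them. We use this to recover $P$ from the derivatives of $f$ of order at most $2\delta$. There are far too many such derivatives to treat one at a time, so we control all of them with a single ideal.

\subsection{Our results}

In the next two theorems, $\F$ is any field, $n$ exceeds an absolute constant, and $d,\delta$ are integers with $2\le d\le n^{1/25}$ and $\delta\ge0$. Neither theorem restricts the individual degree or any fan-in.

The first theorem directly strengthens the main theorem of~\cite{FKS16}. Circuits of product-depth two include $\Sigma\Pi\Sigma\Pi$ and $\Sigma\Pi\Sigma\Pi\Sigma$ circuits.

\begin{theorem}\label{thm:five}
Let $C$ be a circuit over $\F$ of product-depth at most two and formal degree at most $d+\delta$. If $C$ functionally computes $\IMM_{n,d}$ up to weight $d$, then its size is at least
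\[
n^{\frac1{400}\min\{\sqrt d,\ d/(\delta+1)\}-2}.
\]
\end{theorem}

Taking $n=d^{25}$ and $\delta=O(\sqrt d)$ gives the bound $\exp(\Omega(\sqrt d\log d))$ of~\cite{FKS16}. It now holds without the individual degree condition, at depth five, with slack in the formal degree, and for a polynomial in $\mathsf{VP}$. For computation up to weight $d$, the exponent is optimal up to a constant factor for every $\delta\le d-2$ (Proposition~\ref{prop:tight}).

The second theorem covers all depths. It restricts only the degree of the output polynomial. Intermediate gates may have any degree.

\begin{theorem}\label{thm:const}
Let $\Delta\ge1$, and let $C$ be a circuit over $\F$ of product-depth at most $\Delta$ whose output has degree at most $d+\delta$. If $C$ functionally computes $\IMM_{n,d}$ up to weight $d$, then its size is at least
\[
n^{\frac1{120}\left(d/(\delta+1)\right)^{1/5^{\Delta}}-2}.
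\]
\end{theorem}

For constant $\Delta$ and $n=d^{25}$, this is $\exp(n^{\Omega(1)})$ whenever $\delta\le d^{1-\Omega(1)}$, and it is superpolynomial whenever $\delta=o(d)$. A circuit that outputs $\IMM_{n,d}$ itself satisfies the hypothesis with $\delta=0$. Thus the theorem also answers the question of~\cite{AGKST22}, and has the following consequence.

\begin{corollary}\label{cor:det}
Over any field and for any constant $\Delta$, a circuit of product-depth $\Delta$ whose output is the $N\times N$ determinant or permanent has size $\exp\bigl(\Omega(N^{1/(26\cdot5^\Delta)}\log N)\bigr)$. For growing $\Delta$, the size is superpolynomial as long as $5^\Delta=o(\log N)$.
\end{corollary}

These results do not give lower bounds against $\mathsf{ACC}^0$. The circuits that arise in that connection have degree much larger than $d$.

\paragraph{Comparison to other functional lower bounds:}
Chillara~\cite{Chi21} proved a bound of $n^{\Omega(\sqrt{d/r})}$ for $\IMM_{n,d}$, with $\log^2n\ll d\le n^{0.01}$, against depth-$4$ circuits of formal degree $d$ and individual degree $r\le(\log n)/12$. Theorem~\ref{thm:five} subsumes this. The same paper also treats sums of powers, and Hakoniemi, Limaye and Tzameret~\cite{HLT24}, extending~\cite{GHT22}, give superpolynomial bounds at constant depth for individual degree $O(\log\log n)$. Those two results bound the individual degree in place of the total degree, so they are incomparable with ours.

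\paragraph{Comparison to syntactic lower bounds:}
The closest work is OpenAI's bound of $n^{\Omega(\sqrt n)}$ for homogeneous depth-$5$ circuits that output $\IMM_{n,n}$ in characteristic zero~\cite{Ope26}. Its range $d=n$ is not covered here. In our range, we allow functional computation, inhomogeneous circuits, every field and every constant depth. For $d=O(\log n)$ and $\delta=0$, the exponents in~\cite{LST21,BDS22,For24} depend on $\Delta$ more favourably than ours. The gain in Theorem~\ref{thm:const} is that $d$ can be polynomial in $n$. New lower bounds for the permanent were announced in November 2026 (see~\cite{Goe26}). We have not examined them, and claim no priority for the permanent in Corollary~\ref{cor:det}.

\paragraph{Techniques and their sources:}
We split the variables into sets $\vy$ and $\vz$, and assign bidegree $(i,j)$ the \emph{imbalance} $\theta i-j$. Imbalance as a source of rank deficiency, and the choice $\theta=\sqrt2$, come from~\cite{LST21}; see also the residues of~\cite{AGKST22}. Our measure is a multilinear version of the differentiation--multiplication operator of~\cite{Ope26}, projected in the spirit of~\cite{KLSS14}. From~\cite{Ope26} we also take the idea of routing a product through a small intermediate space, the balanced ordering of the matrices, and the use of $\theta$ close to $1$ at depth five. Passing to a random sub-program of $\IMM$ follows~\cite{KS14}. Writing a product as an exponential is a form of the Newton identities used in~\cite{SW01,LST21}, and the transfer to positive characteristic is from~\cite{For24}.

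The main new step is the structure theorem in Section~\ref{sec:const}. We never homogenize or expand the circuit. Instead, for each gate we set a few unbalanced powers to zero, and show that every gate and its low-order derivatives then have small degree. In particular, each high-degree component of the output is a short sum of products, each with a factor of unbalanced bidegree. This is a bigraded relative of the degree-restricted strength of~\cite{GGIL22}. Our measure shows that $\IMM_{n,d}$ has no such expression. All proofs are self-contained.

\subsection{Organization of the paper}
Section~\ref{sec:notation} fixes notation. Section~\ref{sec:measure} defines the measure, and Section~\ref{sec:imm} shows that it is large for a restriction of $\IMM_{n,d}$. Theorem~\ref{thm:five} is proved in Section~\ref{sec:five}. Theorem~\ref{thm:const} and Corollary~\ref{cor:det} are proved in Section~\ref{sec:const}.

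\section{Notation}\label{sec:notation}

\begin{itemize}
\item The set of all $dn^2$ variables is $\vx$. \emph{Layer} $t$ consists of the variables $x^{(t)}_{i,j}$. A \emph{path} is the set of variables in a monomial of $\IMM_{n,d}$.

\item For an exponent vector $\ve$, we write $|\ve|$ for the sum of its entries and $\supp\ve$ for its support. For $T\subseteq\vx$, the product of the variables in $T$ is $\vx_T$. The linear map $\ml$ sends $\vx^{\ve}$ to $\vx_{\supp\ve}$.

\item Let $\vw$ be a fresh copy of $\vx$. The (Hasse) derivatives $\partial_{\ve}f$ are defined by
\[
f^\sharp:=f(\vx+\vw)=\sum_{\ve}(\partial_{\ve}f)(\vx)\,\vw^{\ve}.
\]
Note that $(fg)^\sharp=f^\sharp g^\sharp$.

\item Given a partition $\vx=\vy\sqcup\vz$ and $v=(i,j)$, we write $f_v$ for the component of $f$ of degree $i$ in $\vy$ and degree $j$ in $\vz$. We put $|v|=i+j$.

\item If $J$ is a homogeneous ideal, then $S=\F[\vx]/J$ is graded. A polynomial has \emph{degree at most $K$ in $S$} if its homogeneous components of degree greater than $K$ lie in $J$. The \emph{$\vx$-degree} of an element of $S[\vw]$ is the largest degree of one of its coefficients. Upper bounds on these degrees persist when $J$ is enlarged.

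\item In a circuit, leaves are variables or constants, sum gates compute arbitrary linear combinations, and product gates may have repeated inputs. Every vertex has a path to the output. The \emph{size} is the number of vertices. The \emph{formal degree} is $1$ at a variable and $0$ at a constant; it is the maximum over the inputs at a sum gate, and the sum over the inputs at a product gate.

\item The \emph{level} $\lev(g)$ of a vertex $g$ is the largest number of product gates on a path ending at $g$, counting $g$ itself. The \emph{product-depth} is the level of the output. Every vertex $g$ computes an affine combination of variables and of product gates of level at most $\lev(g)$.
\end{itemize}

\section{The complexity measure}\label{sec:measure}

Fix a real number $\theta\in[1,3/2]$, to be chosen in Sections~\ref{sec:five} and~\ref{sec:const}. All estimates are uniform in $\theta$, $d$ and the field. The \emph{imbalance} of a bidegree is
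\[
\omega(i,j)=\theta i-j .
\]

Let $k_t=\lceil t/(1+\theta)\rceil$. Put layer $t$ in $\vy$ if $k_t>k_{t-1}$, and in $\vz$ otherwise. Let $k=k_d$ and $k'=d-k$. Both are positive, and $\IMM_{n,d}$ has bidegree $V=(k,k')$. The first $t$ edges of a path have imbalance $(1+\theta)k_t-t\in[0,1+\theta)$. Therefore
\begin{equation}\label{eq:balanced}
\omega(V)\ge0,\qquad\text{and any consecutive edges of a path have total imbalance less than }5/2.
\end{equation}
Set
\[
q=n^{1/3},\quad \alpha=q^{-\theta},\quad\beta=q^{-1},\quad n_y=kn^2,\quad n_z=k'n^2,\quad a=\lfloor\alpha n_y\rfloor,\quad b=\lfloor\beta n_z\rfloor .
\]
Then $n^{-1/2}\le\alpha\le\beta=n^{-1/3}$. In particular $a\ge d$ and $b+d\le n_z$.

Let $W$ be the vector space whose basis consists of all pairs $(A,B)$ with $A\subseteq\vy$ and $B\subseteq\vz$. Variables $y\in\vy$ and $z\in\vz$ act on $W$ by
\[
y\cdot(A,B)=\begin{cases}(A\setminus\{y\},B)&y\in A,\\0&y\notin A,\end{cases}
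\qquad
z\cdot(A,B)=\begin{cases}(A,B\cup\{z\})&z\notin B,\\0&z\in B.\end{cases}
\]
These operators commute and square to zero. Hence $W$ is an $\F[\vx]$-module on which non-multilinear monomials act as zero.

Let $W_{(i,j)}$ be spanned by the pairs with $|A|=a-i$ and $|B|=b+j$, and let $R=\dim W_{(0,0)}$. A polynomial of bidegree $v$ maps $W_u$ into $W_{u+v}$.

\begin{definition}[The measure]
Let $M(f)$ be the matrix of the map $W_{(0,0)}\to W_V$ given by $f_V$, with rows indexed by the basis of $W_{(0,0)}$. Define $\Gamma(f)=\rank M(\ml f)$.
\end{definition}

Explicitly, the entry of $M(f)$ in row $(A,B)$ and column $(A',B')$ is zero unless $A'\subseteq A$ and $B\subseteq B'$. In that case it is the coefficient of $\vx_{(A\setminus A')\cup(B'\setminus B)}$ in $f$. So $M(f)$ depends only on the multilinear monomials of $f$ of degree $d$.

\begin{lemma}[Functional invariance]\label{lem:invariance}
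If $f$ and $g$ agree at all $0/1$ points with at most $d$ ones, then $\Gamma(f)=\Gamma(g)$.
\end{lemma}
\begin{proof}
The coefficient of $\vx_T$ in $\ml f$ is $\sum_{U\subseteq T}(-1)^{|T\setminus U|}f(\mathbf 1_U)$, and only sets with $|T|=d$ are used.
\end{proof}

\subsection{Multilinearization vs partial derivatives}

Let $E_\delta$ be the set of exponent vectors $\ve$ that have no entry equal to $1$ and satisfy $|\ve|-|\supp\ve|\le\delta$. Such a vector has $|\ve|\ge2|\supp\ve|$, so $|\supp\ve|\le\delta$ and $|\ve|\le2\delta$. Define
\[
\Lambda_\delta f=\sum_{\ve\in E_\delta}\vx_{\supp\ve}\cdot\partial_{\ve}f .
\]

\begin{lemma}\label{lem:lambda}
If $\deg f\le d+\delta$, then $M(\ml f)=M(\Lambda_\delta f)$.
\end{lemma}
\begin{proof}
By linearity, assume $f=\vx^{\vm}$ with $|\vm|\le d+\delta$. Consider $\ve\le\vm$ with no entry equal to $1$. The term $\vx_{\supp\ve}\,\partial_{\ve}f$ is a scalar multiple of $\vx_{\supp\ve}\,\vx^{\vm-\ve}$. This monomial is multilinear for exactly one such $\ve$, namely the one with $e_u=m_u$ where $m_u\ge2$ and $e_u=0$ elsewhere. For that $\ve$ the term equals $\vx_{\supp\vm}=\ml f$.

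If $|\supp\vm|\ne d$, both matrices are therefore zero. If $|\supp\vm|=d$, then $|\ve|-|\supp\ve|=|\vm|-d\le\delta$. So $\ve\in E_\delta$, and the matrices are equal.
\end{proof}

\subsection{Unbalanced ideals}

\begin{definition}[Unbalanced ideals]
For $\lambda>0$, a polynomial is \emph{$\lambda$-unbalanced} if it is bihomogeneous of a bidegree $v$ with $|\omega(v)|\ge\lambda$. A \emph{$(\lambda,N)$-ideal} is an ideal generated by at most $N$ such polynomials.
\end{definition}

\begin{lemma}\label{lem:dim}
For $v=(i,j)$ with $0\le i,j\le d$, we have $\dim W_v\le 2R\,q^{-\omega(v)}$.
\end{lemma}
\begin{proof}
We have $\dim W_{(i,j)}=\binom{n_y}{a-i}\binom{n_z}{b+j}$. Increasing $i$ by one multiplies this by $\frac{a-i}{n_y-a+i+1}\le\frac{\alpha}{1-\alpha}$. Increasing $j$ by one multiplies it by $\frac{n_z-b-j}{b+j+1}\le\frac1\beta$. Finally, $\alpha^i\beta^{-j}=q^{-\omega(v)}$ and $(1-\alpha)^d\ge1-\alpha d\ge1/2$.
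\end{proof}

Both of our circuit upper bounds come from the next lemma. Its conclusion involves no factor for the number of derivatives.

\begin{lemma}\label{lem:ideal}
Let $J$ be a $(\lambda,N)$-ideal. Suppose that $\partial_{\ve}f$ has degree less than $d-\delta$ in $\F[\vx]/J$ whenever $|\ve|\le2\delta$. Then
\[
\rank M(\Lambda_\delta f)\le 2NR\,q^{-\lambda}.
\]
\end{lemma}
\begin{proof}
Since $|\supp\ve|\le\delta$ for $\ve\in E_\delta$, the polynomial $\Lambda_\delta f$ has degree less than $d$ in $\F[\vx]/J$. The ideal $J$ is bihomogeneous, so $(\Lambda_\delta f)_V\in J$. We may therefore write $(\Lambda_\delta f)_V$ as a sum of at most $N$ products $GH$. Here $G$ is a generator, of bidegree $v\le V$, and $H$ has bidegree $V-v$.

If $\omega(v)\ge\lambda$, apply $G$ first, so that $M(GH)$ factors through $W_v$. If $\omega(v)\le-\lambda$, apply $H$ first. Then $M(GH)$ factors through $W_{V-v}$, and $\omega(V-v)\ge\lambda$ by \eqref{eq:balanced}. In both cases Lemma~\ref{lem:dim} gives $\rank M(GH)\le2Rq^{-\lambda}$. The claim follows because rank is subadditive.
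\end{proof}

\section{Iterated matrix multiplication}\label{sec:imm}

For $\Omega\subseteq\vx$, let $\IMM_\Omega$ be obtained from $\IMM_{n,d}$ by setting the variables outside $\Omega$ to zero. We choose $\Omega$ so sparse that $M(\IMM_\Omega)$ contains a large permutation matrix. The resulting rank bound does not depend on the field.

\begin{lemma}\label{lem:imm}
There is a set $\Omega$ with $\Gamma(\IMM_\Omega)\ge R/(4n)$.
\end{lemma}
\begin{proof}
Put each $\vy$-variable in $\Omega$ with probability $1/(\alpha n)$ and each $\vz$-variable with probability $1/n$, all independently. Independently of $\Omega$, choose a uniformly random row $(A,B)$.

Call a path $\pi$ \emph{usable} if $\pi\subseteq\Omega$, $\pi\cap\vy\subseteq A$ and $\pi\cap B=\emptyset$. The nonzero entries of $M(\IMM_\Omega)$ in row $(A,B)$ correspond bijectively to usable paths. The path $\pi$ gives the entry $1$ in column $(A\setminus\pi,\,B\cup(\pi\cap\vz))$. Call a nonzero entry \emph{isolated} if it is the only nonzero entry in its row and the only one in its column. The rank is at least the number of isolated entries.

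\medskip\noindent\emph{The probability of being usable.}
Fix a path $\pi$. We have
\[
\Pr[\pi\cap\vy\subseteq A]=\prod_{t=0}^{k-1}\frac{a-t}{n_y-t}\ge\Bigl(\alpha-\frac d{n_y}\Bigr)^k\ge\alpha^k\bigl(1-d^2n^{-3/2}\bigr).
\]
A union bound gives $\Pr[\pi\cap B=\emptyset]\ge1-d\beta$. Also $\Pr[\pi\subseteq\Omega]=\alpha^{-k}n^{-d}$. These three events are independent, so $\pi$ is usable with probability at least $n^{-d}/2$.

\medskip\noindent\emph{The probability of being isolated.}
Condition on $\pi$ being usable. The sets $\Omega\setminus\pi$, $A\setminus\pi$ and $B$ remain independent. The first has its original distribution, the second is a uniform $(a-k)$-subset of $\vy\setminus\pi$, and the third is a uniform $b$-subset of $\vz\setminus\pi$.

Let $\pi'\ne\pi$ be another path, and suppose that $\pi'\setminus\pi$ has $i$ variables in $\vy$ and $j$ in $\vz$.
\begin{itemize}
\item For $\pi'$ to give an entry in the same row as $\pi$, these $i+j$ variables must lie in $\Omega$, and the $i$ variables from $\vy$ must lie in $A$. This has probability at most $(\alpha n)^{-i}n^{-j}\alpha^i=n^{-(i+j)}$.
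\item For $\pi'$ to give an entry in the same column, these variables must lie in $\Omega$, and the $j$ variables from $\vz$ must lie in $B$. This has probability at most
\[
(\alpha n)^{-i}n^{-j}\Bigl(\frac{\beta}{1-n^{-2}}\Bigr)^j\le2n^{-(i+j)}q^{\omega(i,j)}.
\]
\end{itemize}

Consider the maximal runs of positions $t$ at which the vertices $p'_t$ of $\pi'$ differ from the vertices $p_t$ of $\pi$. Say there are $m\ge1$ runs. A run of $\ell-1$ positions changes the edges in an interval of $\ell$ layers. These $m$ intervals are disjoint, and they contain exactly the edges of $\pi'\setminus\pi$. By \eqref{eq:balanced} we have $q^{\omega(i,j)}\le n^{5m/6}$, so the two probabilities above sum to at most $3n^{-(i+j)}n^{5m/6}$.

There are at most $d^{2m}$ choices of the intervals. The intervals determine $i+j$, and given them there are at most $n^{i+j-m}$ choices of $\pi'$. The entry of $\pi$ therefore fails to be isolated with conditional probability at most
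\[
3\sum_{m\ge1}\bigl(d^2n^{-1/6}\bigr)^m\le\frac12 .
\]

There are $R$ rows and $n^{d-1}$ paths. So the expected number of isolated entries is at least $R\cdot n^{d-1}\cdot\frac12n^{-d}\cdot\frac12=R/(4n)$, and some $\Omega$ attains this.
\end{proof}

\begin{corollary}\label{cor:hard}
Suppose that $C$ functionally computes $\IMM_{n,d}$ up to weight $d$, and that its output has degree at most $d+\delta$. After some variables of $C$ are set to zero, its output $f$ satisfies
\[
\rank M(\Lambda_\delta f)\ge R/(4n).
\]
\end{corollary}
\begin{proof}
Take $\Omega$ from Lemma~\ref{lem:imm} and set the other variables to zero. Then $\deg f\le d+\delta$, and $f$ agrees with $\IMM_\Omega$ at all $0/1$ points with at most $d$ ones. Apply Lemmas~\ref{lem:invariance} and~\ref{lem:lambda}.
\end{proof}

Setting variables to zero does not increase the size, the product-depth or the formal degree.

\section{Functional lower bounds for depth-$5$ circuits}\label{sec:five}

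In this section, $\tau$ is a positive even integer with $\tau\le\frac18\min\{\sqrt d,\,d/(\delta+1)\}$, and $\theta=1+\frac1{2\tau}$. These choices give $\delta\le d/16$, $\tau\le d/8$, $4\delta\tau\le d/2$ and $2\tau^2\le d/32$. Hence
\begin{equation}\label{eq:room}
d-\delta-\tau\ge2\tau(2\delta+\tau).
\end{equation}
We will also use that
\begin{equation}\label{eq:gap}
|\omega(i,j)|\ge1/4\qquad\text{whenever }\tau\le i+j<2\tau .
\end{equation}
To see this, write $\omega(i,j)=(i-j)+\frac i{2\tau}$. If $i\ge j$, then $i\ge\tau/2$ and $\omega(i,j)\ge1/4$. If $i<j$, then $i<\tau$ and $\omega(i,j)\le-1/2$.

\subsection*{Upper bound on the complexity of the model}

\begin{lemma}\label{lem:five}
Let $f$ be the output of a circuit of size $s$, product-depth at most two and formal degree at most $d+\delta$. There is a $\bigl(\tau/8,\,s(4d)^{\tau/2}\bigr)$-ideal $J$ such that $f^\sharp$ has $\vx$-degree less than $d-\delta$ in $(\F[\vx]/J)[\vw]$.
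\end{lemma}
\begin{proof}
We add at most $(4d)^{\tau/2}$ generators to $J$ for each product gate. Throughout, $S$ denotes the current quotient $\F[\vx]/J$.

\medskip\noindent\emph{Product gates of level one.}
Such a gate computes a scalar times a product $P$ of at most $d+\delta\le2d$ affine forms. Each form is the sum of a constant, a linear form in $\vy$ and a linear form in $\vz$. Add to $J$ every product of $\tau/2$ of these $\vy$-parts, and every product of $\tau/2$ of these $\vz$-parts. This adds at most $2(2d)^{\tau/2}\le(4d)^{\tau/2}$ generators, each $(\tau/2)$-unbalanced.

In the expansion of $P^\sharp$, a term of $\vx$-degree at least $\tau$ contains $\tau/2$ parts of the same kind, and so it vanishes in $S[\vw]$. Thus $P^\sharp$ has $\vx$-degree less than $\tau$. Since $\tau\ge2$, the same holds for every vertex of level at most one.

\medskip\noindent\emph{Product gates of level two.}
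Such a gate computes $P=Q_1\cdots Q_r$, where $Q_j$ is computed at level at most one, with formal degree $D_j$, and $\sum_jD_j\le d+\delta$. Put $d_j=\min\{D_j,\tau\}$. In $S[\vw]$ we have
\begin{equation}\label{eq:top}
Q_j^\sharp=T_j+(\text{terms of $\vx$-degree less than }d_j),
\end{equation}
where $T_j\in\F[\vx]$ is homogeneous of degree $d_j$ and does not involve $\vw$. Indeed, if $D_j<\tau$ we take $T_j$ to be the degree-$D_j$ component of $Q_j$. If $D_j\ge\tau$, the first step lets us take $T_j=0$.

If $\sum_jd_j<d-\delta$, then $P^\sharp$ already has $\vx$-degree less than $d-\delta$. Otherwise, give $Q_j$ the weight $d_j$, and group the factors greedily into $m$ bundles of weights $u_1,\dots,u_m\in[\tau,2\tau)$ and a remainder of weight less than $\tau$. By \eqref{eq:room},
\[
m\ge\frac{d-\delta-\tau}{2\tau}\ge2\delta+\tau .
\]
Let $U_l$ be the product of the $T_j$ in bundle $l$. By \eqref{eq:top}, the product of the $Q_j^\sharp$ in that bundle equals $U_l+L_l$, where $L_l$ has $\vx$-degree less than $u_l$.

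Together, the $U_l$ have at most $\sum_l(u_l+1)\le4d$ bihomogeneous components, and each component is $(1/4)$-unbalanced by \eqref{eq:gap}. Add to $J$ every product of $\tau/2$ of these components whose imbalances have the same sign. This adds at most $(4d)^{\tau/2}$ generators, each $(\tau/8)$-unbalanced. By pigeonhole, any product of $\tau$ of the $U_l$ now lies in $J$.

Expand $P^\sharp$ by choosing $U_l$ or $L_l$ from each bundle. A term that chooses $U_l$ at least $\tau$ times vanishes. Any other term chooses $L_l$ at least $m-\tau+1\ge2\delta+1$ times. Its $\vx$-degree is then at most $\sum_jd_j-(2\delta+1)<d-\delta$.

\medskip
Finally, $f$ is an affine combination of variables and product gates, and $\tau\le d-\delta$. The lemma follows.
\end{proof}

\subsection*{Wrapping up the proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
Let $\mu=\min\{\sqrt d,\,d/(\delta+1)\}$. If $\mu<16$, the claimed bound is trivial. Otherwise let $\tau$ be the largest even integer that is at most $\mu/8$.

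Restrict $C$ as in Corollary~\ref{cor:hard}, and let $s$ be its size. Lemmas~\ref{lem:five} and~\ref{lem:ideal} give
\[
\frac{R}{4n}\le2s(4d)^{\tau/2}R\,n^{-\tau/24}.
\]
For large $n$ we have $4d\le n^{1/24}$, so $s\ge n^{\tau/48}/(8n)$. Since $\tau>\mu/8-2$, this is at least $n^{\mu/400-2}$.
\end{proof}

\subsection*{Tightness}

There is a standard homogeneous $\Sigma\Pi\Sigma\Pi$ circuit of size $n^{O(\sqrt d)}$ that outputs $\IMM_{n,d}$. It cuts the layers into about $\sqrt d$ blocks and sums over the vertices at the cuts. The following construction matches the other term in the exponent of Theorem~\ref{thm:five}.

\begin{proposition}\label{prop:tight}
For $0\le\delta\le d-2$, there is a $\Pi\Sigma\Pi$ circuit of formal degree $d+\delta$, individual degree at most $2$ and size $n^{O(d/(\delta+1))}$ that functionally computes $\IMM_{n,d}$ up to weight $d$.
\end{proposition}
\begin{proof}
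Choose $1=t_0<t_1<\dots<t_{\delta+1}=d$ with gaps at most $\ell=\lceil(d-1)/(\delta+1)\rceil$. Let $Q_r$ be the sum of the distinct monomials obtained by restricting a path to the layers $t_{r-1},\dots,t_r$. It has at most $n^{\ell+2}$ monomials. The product $Q_1\cdots Q_{\delta+1}$ has formal degree $d+\delta$, and each variable occurs in at most two of its factors.

Take an input with at most $d$ ones. If some layer contains no one, then both the product and $\IMM_{n,d}$ vanish. Otherwise every layer contains exactly one. Any two consecutive layers occur together in some $Q_r$. So the product equals $1$ if the chosen edges form a path, and $0$ if they do not.
\end{proof}

\section{Functional lower bounds for constant-depth circuits}\label{sec:const}

In this section $\theta=\sqrt2$. Fix a real number $\lambda\ge3$, and put
\[
\mu=40\lambda,\qquad\varphi(K)=\mu K^{11/5},\qquad K_0=1,\qquad K_{t+1}=\varphi(\varphi(K_t)).
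\]
For $K\ge1$ we have $\varphi(K)\ge3K$ and $\mu\varphi(K)\le(\mu K)^{11/5}$. As $(11/5)^2<5$, it follows that
\begin{equation}\label{eq:growth}
\Delta\le K_\Delta\le\mu^{5^\Delta-1}.
\end{equation}

\subsection*{A structure theorem in characteristic zero}

Let $\K$ be a field of characteristic zero. In this subsection, $J$ is an ideal of $\K[\vx]$ generated by $\lambda$-unbalanced polynomials, and $S=\K[\vx]/J$.

The first lemma shows that a few generators suffice to bound the degree of all powers of a given polynomial. Since $\sqrt2$ is irrational, $\omega(v)\neq0$ for $v\ne(0,0)$.

\begin{lemma}\label{lem:nil}
Let $K\ge1$, and let $u$ be a polynomial of degree at most $K$ with zero constant term. Suppose that $J$ contains
\[
(u_v)^{\lceil\lambda/|\omega(v)|\rceil}\qquad\text{for all $v$ with }1\le|v|\le K .
\]
Then $u$ is nilpotent in $S$, and every element of $\K[u]$ has degree at most $\varphi(K)$ in $S$. The listed polynomials are $\lambda$-unbalanced, and there are at most $4K^2$ of them.
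\end{lemma}
\begin{proof}
The last sentence is immediate, since at most $(K+1)^2\le4K^2$ bidegrees have $|v|\le K$.

Let $v\ne v'$ be two such bidegrees, possibly including $(0,0)$, and write $v-v'=(i,j)$. Then $|i|,|j|\le K$, and
\[
|\omega(v)-\omega(v')|=\frac{|2i^2-j^2|}{|\sqrt2\,i+j|}\ge\frac1{3K}.
\]
So the $m$-th smallest positive value of $\omega(v)$ is at least $m/(3K)$, and the same holds for the absolute values of the negative ones. Using $\ln K\le2K^{1/5}$, we get
\[
\sum_{1\le|v|\le K}\frac1{|\omega(v)|}\le6K\bigl(1+\ln(4K^2)\bigr)\le40K^{6/5}.
\]

Each power $u^m$ is a linear combination of products $\prod_v(u_v)^{m_v}$ with $\sum_vm_v=m$. If such a product is nonzero in $S$, then $m_v<\lambda/|\omega(v)|$ for every $v$. Its degree $\sum_vm_v|v|$ is then at most $\lambda K\cdot40K^{6/5}=\varphi(K)$. That degree is also at least $m$, so $u^m=0$ in $S$ for $m>\varphi(K)$.
\end{proof}

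We now define the property that is carried up the circuit.

\begin{definition}[Tame polynomials]
A polynomial $f$ is \emph{$K$-tame} modulo $J$ if, for every $\ve$, the derivative $\partial_{\ve}f$ has degree at most $K(|\ve|+1)$ in $S$.
\end{definition}

Affine forms are $1$-tame modulo any ideal. Linear combinations of $K$-tame polynomials are $K$-tame. Tameness is preserved when $K$ or $J$ is enlarged. The next lemma handles products, with no dependence on their fan-in.

\begin{lemma}\label{lem:product}
Let $K\ge1$. Let $\mathcal Q$ be a finite set of polynomials with nonzero constant terms, each $K$-tame modulo $J$. Let $\mathcal P$ be a finite set of products of members of $\mathcal Q$, with repetitions allowed. Then we can add at most $4(|\mathcal Q|+|\mathcal P|)\varphi(K)^2$ $\lambda$-unbalanced generators to $J$ so that every member of $\mathcal P$ becomes $\varphi(\varphi(K))$-tame.
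\end{lemma}
\begin{proof}
Write $K'=\varphi(K)$ and $K''=\varphi(K')$. After scaling, assume that every $Q\in\mathcal Q$ has constant term $1$. The letter $S$ always denotes the current quotient. Identities and degree bounds in $S$ survive later additions to $J$.

\medskip\noindent\emph{Inverses and logarithms of the factors.}
Tameness with $\ve=0$ gives $Q=1+u_Q$ in $S$, where $u_Q$ is the sum of the homogeneous components of $Q$ of degrees between $1$ and $K$. Add the generators of Lemma~\ref{lem:nil} for every $u_Q$. Then $u_Q$ is nilpotent in $S$, so
\[
Q^{-1}=\sum_{m\ge0}(-u_Q)^m\qquad\text{and}\qquad\log Q=\sum_{m\ge1}\frac{(-1)^{m-1}}{m}\,u_Q^m
\]
are finite sums. By Lemma~\ref{lem:nil}, both have degree at most $K'$ in $S$.

\medskip\noindent\emph{The products.}
Let $P=\prod_QQ^{m_Q}$ belong to $\mathcal P$. The element $\sum_Qm_Q\log Q$ of $S$ is nilpotent and has degree at most $K'$. Represent it by a polynomial $u_P$ of degree at most $K'$ with zero constant term. The usual identities for $\exp$ and $\log$ hold for nilpotent elements of a commutative $\mathbb Q$-algebra. Hence
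\[
P=\sum_{m\ge0}\frac{u_P^m}{m!}\qquad\text{in }S,
\]
and this sum is finite. Add the generators of Lemma~\ref{lem:nil} for every $u_P$, with $K'$ in place of $K$. Now $P$ has degree at most $K''$ in $S$. In total we have added at most $4|\mathcal Q|K^2+4|\mathcal P|K'^2$ generators.

\medskip\noindent\emph{The derivatives.}
No further generators are needed. Let $\mathcal T$ be the set of elements of $S[\vw]$ in which the coefficient of $\vw^{\ve}$ has degree at most $3K'|\ve|$ for every $\ve$. This is a subring. For $Q\in\mathcal Q$,
\[
Q^{-1}Q^\sharp=1+\sum_{\ve\ne0}\bigl(Q^{-1}\partial_{\ve}Q\bigr)\vw^{\ve}.
\]
For $\ve\ne0$, the coefficient of $\vw^{\ve}$ has degree at most $K'+K(|\ve|+1)\le3K'|\ve|$. So $Q^{-1}Q^\sharp\in\mathcal T$, and
\[
P^\sharp=P\cdot\prod_Q\bigl(Q^{-1}Q^\sharp\bigr)^{m_Q}\in P\cdot\mathcal T .
\]
Thus $\partial_{\ve}P$ has degree at most $K''+3K'|\ve|\le K''(|\ve|+1)$ in $S$.
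\end{proof}

To apply this lemma, we need the inputs of every product gate to have nonzero constant terms. Making all the coefficients generic achieves this, and it also moves the circuit into characteristic zero.

Let $C$ be a circuit over any field $\F$. Introduce indeterminates $\mathbf c$, and define by induction on the level
\begin{equation}\label{eq:generic}
Q_g=c_g+\sum_{x\in\vx}c_{g,x}\,x+\sum_{h:\ \lev(h)\le\lev(g)}c_{g,h}\,P_h,
\qquad
P_h=\prod_gQ_g^{m_{h,g}} .
\end{equation}
Here $g$ ranges over vertices, $h$ ranges over product gates, and $m_{h,g}$ is the number of times $g$ is an input of $h$. The definition is not circular, because $m_{h,g}>0$ implies $\lev(g)<\lev(h)$.

The \emph{generic output} of $C$ is the polynomial $\tilde f=Q_{\mathrm{out}}\in\mathbb Z[\mathbf c][\vx]$, where $\mathrm{out}$ is the output vertex. Every vertex computes an affine combination of the form used in \eqref{eq:generic}. So some substitution of elements of $\F$ for $\mathbf c$ turns $\tilde f$ into the output of $C$.

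\begin{theorem}[Structure theorem]\label{thm:structure}
Let $C$ have size $s$ and product-depth at most $\Delta$, and let $\K=\mathbb Q(\mathbf c)$. The generic output of $C$ is $K_\Delta$-tame modulo some $(\lambda,\,8sK_\Delta^3)$-ideal of $\K[\vx]$.
\end{theorem}
\begin{proof}
Each $Q_g$ has a nonzero constant term, since $c_g$ does not occur in any other summand of its definition.

We show by induction on $t\le\Delta$ that, for a suitable ideal, every $Q_g$ and $P_h$ of level at most $t$ is $K_t$-tame. At level $0$ there are only affine forms, and the zero ideal works.

For the step from $t$ to $t+1$, apply Lemma~\ref{lem:product} to the $Q_g$ of level at most $t$ and the $P_h$ of level $t+1$. It adds at most $8s\varphi(K_t)^2\le8sK_\Delta^2$ generators, and makes these $P_h$ $K_{t+1}$-tame. Each $Q_g$ of level $t+1$ is then a linear combination of $K_{t+1}$-tame polynomials.

There are $\Delta$ steps, and $\Delta\le K_\Delta$ by \eqref{eq:growth}. This gives the stated number of generators.
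\end{proof}

\subsection*{Upper bound on the complexity of the model}

\begin{lemma}\label{lem:const}
Suppose that $K_\Delta(2\delta+1)<d-\delta$. Let $f$ be the output of a circuit of size $s$ and product-depth at most $\Delta$ over any field $\F$. Then
\[
\rank M(\Lambda_\delta f)\le16sK_\Delta^3\,R\,q^{-\lambda}.
\]
\end{lemma}
\begin{proof}
Let $\tilde f$ be the generic output, and take the ideal given by Theorem~\ref{thm:structure}. For $|\ve|\le2\delta$, the derivative $\partial_{\ve}\tilde f$ has degree at most $K_\Delta(2\delta+1)<d-\delta$ in the quotient. Lemma~\ref{lem:ideal}, applied over $\mathbb Q(\mathbf c)$, gives the stated bound for $M(\Lambda_\delta\tilde f)$.

The entries of $M(\Lambda_\delta\tilde f)$ are integer linear combinations of the coefficients of $\tilde f$, so they lie in $\mathbb Z[\mathbf c]$. Every minor of order greater than the bound is thus the zero element of $\mathbb Z[\mathbf c]$. The ring homomorphism $\mathbb Z[\mathbf c]\to\F$ that sends $\tilde f$ to $f$ sends this matrix to $M(\Lambda_\delta f)$. The same minors therefore vanish over $\F$.
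\end{proof}

\subsection*{Wrapping up the proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Let $\mu=(d/(\delta+1))^{1/5^\Delta}$ and $\lambda=\mu/40$. If $\mu<120$, the claimed bound is trivial, so assume $\lambda\ge3$. By \eqref{eq:growth},
\[
1\le K_\Delta\le\frac{d}{120(\delta+1)} .
\]
Hence $\delta\le d/120$ and $K_\Delta(2\delta+1)\le d/60<d-\delta$.

Restrict $C$ as in Corollary~\ref{cor:hard}, and let $s$ be its size. Since $16K_\Delta^3\le d^3$, Lemma~\ref{lem:const} gives
\[
\frac R{4n}\le s\,d^3R\,n^{-\lambda/3}.
\]
For large $n$ we have $4d^3\le n$. So $s\ge n^{\lambda/3-2}=n^{\mu/120-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
Let $d=\lfloor N^{1/26}\rfloor$ and $n=d^{25}$. We use the standard projection of~\cite{Val79}. In the layered graph whose source-to-sink paths give $\IMM_{n,d}$, identify the source with the sink, and put a loop of weight $1$ on every other vertex. The resulting graph has $(d-1)n+1\le N$ vertices. Pad it to $N$ vertices with isolated loops of weight $1$.

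Each cycle cover consists of one cycle of length $d$, which corresponds to a path, together with loops. So the weighted adjacency matrix has permanent $\IMM_{n,d}$ and determinant $(-1)^{d-1}\IMM_{n,d}$. Theorem~\ref{thm:const} with $\delta=0$ gives the first claim. For the second, note that $d^{1/5^\Delta}\to\infty$ when $5^\Delta=o(\log N)$.
\end{proof}

\section{Open problems}

\begin{itemize}
\item Can one prove superpolynomial functional lower bounds for $\IMM_{n,d}$ against depth-$4$ circuits of formal degree $2d$? By Proposition~\ref{prop:tight}, such a proof must use inputs with more than $d$ ones, even for individual degree $2$. The question of~\cite{FKS16} on sums of powers of unrestricted degree also remains open.
\item Can the exponent $1/5^\Delta$ in Theorem~\ref{thm:const} be replaced by $1/\mathrm{poly}(\Delta)$? The loss in our proof comes from the two applications of Lemma~\ref{lem:nil} at each level.
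\end{itemize}

\end{document}
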